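\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\pP}{{\mathbb P}}
\newcommand{\HH}{{\cal H}}
\newcommand{\LL}{{\cal L}}
\newcommand{\MM}{{\cal M}}
\newcommand{\NN}{{\cal N}}
\newcommand{\OO}{{\cal O}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Energy bounds for unstable CGL equations\\ without nonlinear damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\textbf{Abstract.}
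The complex Ginzburg--Landau (CGL) equation
$$
\dot u-(1+ia)\Delta u-Ru-i|u|^pu=\e\eta(t,x),\qquad \dim x=n,
$$
where $a>0$ and $0<p\le4/n$, is linearly unstable for $R>0$ and has no nonlinear damping. For $n=1$, $p=2$, $\e=0$ it is the Bretherton--Spiegel model of dispersive chaos. Its periodic solutions stay bounded in simulations, although some exact solutions grow exponentially. We prove that an arbitrarily weak non-degenerate homogeneous force $\e\eta$, white in time, saturates the instability for every $R$. The mean energy per unit volume has a bound independent of the period and of the initial data. In the stationary regime, for large $R$ and large periods, it equals $R^{2/p}$ up to a power of $\ln(R/\e)$. As a consequence, the equation has a stationary and homogeneous solution in $\R^n$. With Dirichlet boundary conditions we prove boundedness without any force.
}

\tableofcontents

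\section{Introduction}

This paper deals with the CGL equation
\begin{equation}\label{1}
\dot u-(1+ia)\Delta u-Ru-i|u|^pu=\e\eta(t,x),\qquad \dim x=n,
\end{equation}
where $a>0$, $R\ge0$ and $0<p\le 4/n$. This range includes the cubic nonlinearity in dimensions one and two. The equation is the focusing NLS equation with viscosity and linear pumping. All Fourier modes with $|k|^2<R$ are unstable, while the nonlinearity only rotates the phase of $u$ and does not enter the energy balance.

Bretherton and Spiegel \cite{BS83} considered \eqref{1} with $n=1$, $p=2$, $\e=0$ as an amplitude equation for oscillatory convection, and found numerically that solutions remain bounded. A regime of this kind was later observed in experiments and named \emph{dispersive chaos} \cite{GKW91}. The physical explanation is that a large wave breaks up into short waves, which the viscosity absorbs. Our goal is to prove that this mechanism does bound the energy.

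We impose periodic boundary conditions,
$$
x\in\T_L=\R^n/L\Z^n,\qquad L\ge1 .
$$
If $\e=0$ and $R>0$, then no bound can hold for all solutions, since those independent of $x$ satisfy $|u(t)|=e^{Rt}|u(0)|$. So we keep in the equation a random force of any amplitude $\e\in(0,1]$. It is white in time and homogeneous in space:
\begin{equation}\label{force}
\eta=\frac{\partial}{\partial t}\zeta,\qquad
\zeta(t,x)=L^{-n/2}\sum_{k\in(2\pi/L)\Z^n}b(k)\beta_k(t)e^{ik\cdot x}.
\end{equation}
The real and imaginary parts of the $\beta_k$ are independent standard Brownian motions. The function $b$ is fixed, continuous on $\R^n$, and satisfies
\begin{equation}\label{b}
C_0^{-1}(1+|k|)^{-N}\le b(k)\le C_0(1+|k|)^{-N_0}
\end{equation}
for some $N_0>n/2$ and some integer $N$. In particular,
$$
B_L:=L^{-n}\sum_k b(k)^2\le B<\infty\qquad\forall\,L\ge1 .
$$
We denote the mean energy and the mean dissipation per unit volume by
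$$
M(t)=L^{-n}\,\E\|u(t)\|^2,\qquad D(t)=L^{-n}\,\E\|\nabla u(t)\|^2 .
$$
They are related by the balance
\begin{equation}\label{bal}
\dot M=-2D+2RM+2\e^2B_L ,
\end{equation}
which by itself allows $M$ to grow as $e^{2Rt}$. Our main result is the following.
\smallskip

\noindent
{\bf Theorem A.} There is $\kappa=\kappa(n,p,a,b)$ such that for any $L\ge1$, $R\ge0$, $\e\in(0,1]$ and $u(0)\in L^2(\T_L)$,
\begin{equation}\label{A}
M(t)\le R_t^{2/p}\,\Big(\ln\frac{10R_t}{\e}\Big)^{\kappa}\qquad\forall\,t>0,\quad\text{where }R_t=1+R+\frac1t .
\end{equation}

If the equation contained the nonlinear damping $|u|^pu$, then Jensen's inequality would give $M(t)\le CR_t^{2/p}$. So, up to a logarithm, the conservative nonlinearity has the same effect as a damping of the same degree. Since \eqref{A} does not involve $L$, we can pass to infinite volume. We also show that the power of $R$ is optimal.
\smallskip

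\noindent
{\bf Theorem B.} (i) For any $L\ge1$, $R\ge0$ and $\e\in(0,1]$, eq.~\eqref{1} has a translation-invariant stationary measure on $L^2(\T_L)$. There are $\kappa$ and $C$, depending only on $n,p,a,b$, such that if $R\ge1$, $\Lambda:=\ln(10R/\e)\ge C$ and $L\ge\Lambda^\kappa$, then every stationary solution satisfies
\begin{equation}\label{B}
R^{2/p}\Lambda^{-\kappa}\le M\le R^{2/p}\Lambda^{\kappa}.
\end{equation}
(ii) For any $R\ge0$ and $\e\in(0,1]$, eq.~\eqref{1} in $\R^n$ has a weak solution which is stationary in $t$ and homogeneous in $x$, with $\E|\nabla u|^2<\infty$ and $\E|u|^q<\infty$ for $0<q<p+2$. If $R\ge1$ and $\Lambda\ge C$, then $M=\E|u|^2$ satisfies \eqref{B}.
\smallskip

Weak solutions in $\R^n$ are defined in Section~\ref{S:B}. The proofs rest on two properties. In Section~\ref{S:3} we establish
\smallskip

\noindent
{\bf (instability)} With probability at least $1/3$, a solution does not stay close to a space-independent wave of large amplitude $A$ throughout a cylinder of radius $A^{-p/2}$ and duration $A^{-p}$, both taken up to logarithmic factors. This holds whatever the solution does outside the cylinder.
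\smallskip

\noindent
In Section~\ref{S:4} we average this property over all cylinders and get
\smallskip

\noindent
{\bf (coercivity)} After averaging in time, the mean fraction of the volume where $|u|$ is of a large order $\la$ is at most $\la^{-p-2}D$, up to a logarithmic factor.
\smallskip

In Section~\ref{S:5} we consider Dirichlet boundary conditions, which exclude the growing constants. There the force is not needed, but the bound depends on the domain.
\smallskip

\noindent
{\bf Theorem C.} Let $\e=0$, $a\in\R$, $R\ge0$ and $0<p\le4/n$. Then all solutions of \eqref{1} in a smooth bounded domain $\OO$ with the condition $u|_{\partial\OO}=0$ satisfy $\|u(t)\|\le C(1+2^{-t}\|u(0)\|)$, where $C=C(p,a,R,\OO)$.
\medskip

In the physics literature, saturation by nonlinear dispersion has been studied through simulations, special solutions and formal arguments; see \cite{SK91,PSKK98} and the review \cite{AK02}. We know of no earlier time-independent a priori bound for \eqref{1} in the presence of unstable modes. Stochastic CGL equations with a conservative nonlinearity are treated in \cite{K99,KS04,KN13} for Dirichlet conditions and $R=0$, where every mode is damped. In unbounded domains, stationary measures were constructed in \cite{EH01,Rou02} using nonlinear damping, and mixing was proved in \cite{NZ23} using linear damping.

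The closest works are those of Bedrossian and Liss \cite{BL22} and of Bedrossian, Blumenthal, Callis and Liss \cite{BBCL24} on finite-dimensional SDEs with undamped modes; see also \cite{HM15} for stabilisation by noise in the plane. The scheme in which escape from unstable states in logarithmic time gives a time-averaged coercivity of the dissipation is due to \cite{BL22,BBCL24}. In our setting the number of growing modes is unbounded as $L\to\infty$, and a solution may be nearly constant in one region and wild in another, so the escape has to be proved locally in space. For this we use two standard devices, both present in \cite{KN13}. One is to estimate $|u|$ through an equation from which the nonlinearity has dropped out (cf.\ \cite{K99}). The other is to compare two solutions whose noises differ by an admissible shift (see \cite{KS12}). In proofs of mixing the shift brings the two solutions together. Here we choose it to drive them apart.

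\bigskip
\textbf{Notation.}
We write $\nu=1+ia$, $\lag u,v\rag=\Re\int u\bar v$ and $\|u\|^2=\lag u,u\rag$. The exponent dual to $q$ is $q'$. For a time interval $I$ and a domain $\OO$ we set
\begin{gather*}
\HH(I,\OO)=C(I,L^2(\OO))\cap L^2(I,H^1(\OO)),\\
\|u\|_{\HH(I,\OO)}=\sup_{t\in I}\|u(t)\|_{L^2(\OO)}+\|u\|_{L^2(I,H^1(\OO))},
\end{gather*}
where $H^1$ carries the inhomogeneous norm. Unless stated otherwise, the constants $C,C_j,K,K_j,\kappa$ depend only on $n,p,a,b$. When a parameter $T\ge4$ is given, $X\prec Y$ means that $X\le T^CY$.

\section{Solutions and their local energy balance}

\subsection{Strong solutions}

Let $\OO$ be $\T_L$, or $\R^n$, or a ball of radius $\ge1$. Since $p\le4/n$, the Gagliardo--Nirenberg and H\"older inequalities give
\begin{equation}\label{GN}
|u|_{L^q(I\times\OO)}\le C\|u\|_{\HH(I,\OO)},\qquad 2\le q\le p+2,
\end{equation}
with $C$ independent of $I$ and $\OO$. A \emph{strong solution} of \eqref{1} is an adapted process whose trajectories a.s.\ belong to $\HH([0,t],\T_L)$ for each $t$ and satisfy the equation in the sense of distributions. The next result is standard, and we recall the argument.

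\begin{proposition}\label{P:wp}
For any $u_0\in L^2(\T_L)$ there is a unique strong solution with $u(0)=u_0$. It is a measurable function of $(u_0,\zeta)$, satisfies $\E\|u\|^2_{\HH([0,t],\T_L)}<\infty$, and defines a Feller Markov process in $L^2(\T_L)$. For any real Lipschitz function $\psi(x)$,
\begin{equation}\label{loc}
\begin{split}
d\int\psi|u|^2=2\Big(&-\int\psi|\nabla u|^2-\lag\nu\nabla u,u\nabla\psi\rag\\
&+R\int\psi|u|^2+\e^2B_L\int\psi\Big)dt+2\e\lag\psi u,d\zeta\rag .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Let $q=p+2$. By the energy estimate and \eqref{GN}, on a bounded time interval a solution of $\dot w=\nu\Delta w+Rw+f$ satisfies
$$
\|w\|_\HH\le C'\big(\|w(0)\|+|f|_{L^{q'}}\big),
$$
where $C'$ depends on $R$ and the interval. Also,
$$
\big||u|^pu-|v|^pv\big|_{L^{q'}}\le C\big(|u|_{L^q}+|v|_{L^q}\big)^p|u-v|_{L^q}.
$$
The solution $z$ of the linear stochastic equation with $z(0)=u_0$ belongs to $\HH$ a.s., because $\zeta$ is a Wiener process in $L^2$. Hence the Duhamel map is a contraction of a small ball in $L^q$ on any interval where $|z|_{L^q}$ is small. This gives an adapted local solution, which extends as long as its $L^q$-norm is finite. Splitting time into intervals where the $L^q$-norms are small, we get uniqueness and pathwise continuity in $u_0$, and hence the Markov and Feller properties.

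To get \eqref{loc} we mollify in $x$, apply It\^o's formula and remove the mollification. This is legitimate since $u\in L^q$ and $|u|^pu\in L^{q'}$. The nonlinear term disappears, as $\Re(i|u|^{p+2})=0$. Finally, \eqref{loc} with $\psi=1$ and the Burkholder and Gronwall inequalities bound $\E\|u\|_\HH^2$ on bounded intervals up to the time of existence. By \eqref{GN}, the solution is global.
\end{proof}

Taking $\psi=1$ and the expectation in \eqref{loc}, we obtain \eqref{bal}.

\subsection{Rescaled equation}\label{S:22}

Fix $x_0\in\T_L$, $\sigma\in\{0,1\}$ and $m\in\C$ with $A:=|m|\ge1$. Set
\begin{equation}\label{resc}
v(s,y)=m^{-1}e^{-i\sigma s}u(\ell^2s,x_0+\ell y),\qquad \ell=A^{-p/2}.
\end{equation}
Then
\begin{equation}\label{v}
dv=\big(\nu\Delta v+R'v+F(v)\big)ds+d\xi,\qquad F(v)=i(|v|^p-\sigma)v,
\end{equation}
where $d\xi=\e m^{-1}e^{-i\sigma s}\,d_s\zeta(\ell^2s,x_0+\ell y)$. The new pumping and the new amplitude of the noise are
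$$
R'=R\ell^2,\qquad \e'=\e B_L^{1/2}A^{-1}\ell .
$$
We study $v$ near the constant $\sigma$. The case $\sigma=1$ is used for the upper bounds, and the case $\sigma=0$ for the lower bound in \eqref{B}.

We consider $v$ for $0\le s\le T$ in the balls $O_j=\{|y|<jT^4\}$, $j=1,2,3$, assuming that
\begin{equation}\label{T}
T\ge C_1\ln(2A/\e),\qquad 6\ell T^4<L .
\end{equation}
The large constant $C_1$ is fixed in the proof of Lemma~\ref{L:esc}. Since $T\ge C_1\ln2$, the number $T$ is large as well. The second condition means that $O_3$ corresponds to an embedded ball in $\T_L$. If $\psi$ vanishes outside $O_3$, then \eqref{loc} becomes
\begin{equation}\label{locv}
\begin{split}
d\int\psi|v|^2=2\Big(&-\int\psi|\nabla v|^2-\lag\nu\nabla v,v\nabla\psi\rag\\
&+R'\int\psi|v|^2+\e'^2\int\psi\Big)ds+2\lag\psi v,d\xi\rag .
\end{split}
\end{equation}
If $f(s,y)$ is adapted and vanishes outside $O_3$, then by \eqref{force} the quadratic variation of $\int\lag f,d\xi\rag$ is at most $\e'^2\int|f|^2_{L^1}ds$. So for any stopping time $\tau\le T$, Doob's inequality gives
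\begin{equation}\label{mart}
\E\sup_{s\le\tau}\Big|\int_0^s\lag f,d\xi\rag\Big|\le2\e'\Big(|O_3|\,\E\int_0^\tau\|f\|^2ds\Big)^{1/2}.
\end{equation}

\section{Instability of constant states}\label{S:3}

\subsection{Linearised equation}

Linearising \eqref{v} at $v=\sigma=1$ with $R'=0$, and at $v=\sigma=0$ with $R'=1$, we get the real-linear operators
$$
\LL_1z=\nu\Delta z+ip\Re z,\qquad \LL_0z=\nu\Delta z+z .
$$
In this section $\HH$ without arguments stands for $\HH([0,T],\R^n)$. If $f$ is a finite sum of elements of the spaces $L^2([0,T],H^{-1})$ and $L^{q'}([0,T]\times\R^n)$, $2\le q\le p+2$, we set
$$
[f]=\sup\Big\{\int_0^T|\lag f,\phi\rag|\,ds:\ \|\phi\|_\HH\le1\Big\}.
$$
The next lemma identifies the fastest growing mode. It is the only place where we use that $a>0$.

\begin{lemma}\label{L:lin}
Let $\LL=\LL_0$ or $\LL_1$. There are $\gamma>0$, $k_*\in\R^n$ and $z_*\in\C\setminus\{0\}$ such that:
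\begin{enumerate}
\item[(i)] $(\LL-\gamma)\big(z_*\cos(k_*\cdot y)\big)=0$;
\item[(ii)] if $T\ge1$ and $W\in\HH$ satisfies $\dot W=(\LL-\gamma)W+f$, $W(0)=0$, then $\|W\|_\HH\le CT[f]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $z=z_1+iz_2$ and, for $\beta\ge1$, consider the scalar product
$$
\lag z,w\rag_*=\int(\beta^2z_1w_1+z_2w_2).
$$
We choose the parameters so that (i) holds and
\begin{equation}\label{diss}
\lag\LL z,z\rag_*\le\gamma\lag z,z\rag_*\qquad\forall\,z\in H^1(\R^n).
\end{equation}
For $\LL_0$ we take $\beta=\gamma=z_*=1$ and $k_*=0$. The components of $\LL_1z$ are
$$
\Delta z_1-a\Delta z_2\qquad\text{and}\qquad \Delta z_2+a\Delta z_1+pz_1 ,
$$
and we take
$$
\beta=\frac{1+|\nu|}{a},\qquad\gamma=\frac p{2\beta},\qquad|k_*|^2=\frac{\gamma}{|\nu|},\qquad z_*=1+i\beta .
$$
Since $a(\beta^2-1)=2\beta$, we have
$$
\lag\LL_1z,z\rag_*=-\|\nabla(\beta z_1-z_2)\|^2+p\int z_1z_2\le\gamma\lag z,z\rag_* .
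$$
Assertion (i) amounts to the relations $|k_*|^2(a\beta-1)=\gamma$ and $p-|k_*|^2(\beta+a)=\gamma\beta$. They hold because $a\beta-1=|\nu|$ and $\beta+a=\beta|\nu|$.

To prove (ii), multiply the equation by $W$ in $\lag\cdot,\cdot\rag_*$. By \eqref{diss},
$$
\sup_s\|W(s)\|^2\le C[f]\,\|W\|_\HH .
$$
Multiplying it by $W$ in $\lag\cdot,\cdot\rag$, we then get
$$
\int_0^T\|W\|^2_{H^1}ds\le C\int_0^T\|W\|^2ds+[f]\,\|W\|_\HH\le CT[f]\,\|W\|_\HH .
$$
These two estimates imply (ii).
\end{proof}

\subsection{Escape from a neighbourhood of a constant}

Let us denote $\alpha=\min\{1,p\}$ and $\delta=T^{-2/\alpha}$.

\begin{lemma}\label{L:esc}
Assume \eqref{T} with a sufficiently large $C_1$. Let either $\sigma=1$ and $R'\le T^{-2}$, or $\sigma=0$ and $R'=1$. Then for any $u_0\in L^2(\T_L)$
$$
\pP\big\{\|v-\sigma\|_{\HH([0,T],O_1)}\le\delta\big\}\le\tfrac23 .
$$
\end{lemma}

\begin{proof}
We add to the force a very small packet of unstable waves. This hardly changes the law of the solution, but the old and the new solution cannot both stay near $\sigma$.
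\smallskip

{\it Step 1} (shift of the noise). Fix a real nonzero function $\varphi\in C_0^\infty(\{|y|<1\})$ and set
$$
\Phi(y)=c_T\,\varphi(y/T^2)\,z_*\cos(k_*\cdot y),
$$
where $c_T>0$ is such that $\|\Phi\|=1$. For large $T$ we have $c_T\le CT^{-n}$. So, by Lemma~\ref{L:lin}(i) with $\LL=\LL_\sigma$,
\begin{equation}\label{Phi}
\|\Phi\|_{H^N}\le C,\qquad\|(\LL-\gamma)\Phi\|\le CT^{-2}.
\end{equation}
Let $\vartheta(s)=\min\{s,1\}$ and
$$
g(s,y)=e^{\gamma(s-T)}\dot\vartheta(s)\Phi(y),\qquad
G(\ell^2s,x_0+\ell y)=\e^{-1}m\ell^{-2}e^{i\sigma s}g(s,y).
$$
By \eqref{T}, we may regard $G$ as a function on $\R_+\times\T_L$. Consider the process $\tilde\zeta(t)=\zeta(t)+\int_0^tG$. By the lower bound in \eqref{b}, the squared Cameron--Martin norm of this shift is at most
$$
C\int_0^\infty\|G\|^2_{H^N}dt\le C\e^{-2}A^{2+p(N+1)}e^{-2\gamma T}\le\tfrac14 ,
$$
if $C_1$ is large. By the Cameron--Martin theorem (see \cite{DZ92}), the laws of $\zeta$ and $\tilde\zeta$ are equivalent, and their relative entropy is at most $1/8$. By Pinsker's inequality, they differ by at most $1/4$ on any measurable set.

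Let $\tilde u$ be the solution corresponding to $(u_0,\tilde\zeta)$, and let $\tilde v$ be its rescaling \eqref{resc}. In $O_1$ it solves \eqref{v} with the additional force $g$. Denote by $Q$ the event in the lemma and by $\tilde Q$ the same event for $\tilde v$. Then $\pP\tilde Q\ge\pP Q-\frac14$. We will show that $\pP(Q\cap\tilde Q)=0$, which gives $\pP Q\le\frac58$.
\smallskip

{\it Step 2} (localised difference). Take a realisation in $Q\cap\tilde Q$ for which both equations hold. Put $w=v-\sigma$, $\tilde w=\tilde v-\sigma$ and $z=\tilde v-v$. In $[0,T]\times O_1$ we have
$$
\dot z=\LL z+\NN+g,\qquad z(0)=0 ,
$$
where $\NN$ is the error of the linearisation. The differential of $F$ satisfies $|dF(v)-dF(\sigma)|\le C(|w|^\alpha+|w|^p)$, so
\begin{equation}\label{N}
|\NN|\le C\big(|w|^\alpha+|w|^p+|\tilde w|^\alpha+|\tilde w|^p+T^{-2}\big)|z| .
\end{equation}
Consider the Lipschitz cut-off
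$$
\chi(y)=\min\Big\{1,\ \big(e^{2-|y|/T^2}-e^{2-T^2}\big)_+\Big\}.
$$
It equals one on the support of $\Phi$, vanishes outside $O_1$, and satisfies
\begin{equation}\label{chi}
|\nabla\chi|\le T^{-2}\big(\chi+e^{2-T^2}\big).
\end{equation}
Set $Z=e^{\gamma(T-s)}\chi z$ and $W=Z-\vartheta\Phi$. Then $W\in\HH$, $W(0)=0$ and
$$
\dot W=(\LL-\gamma)W+f_1+f_2+f_3,
$$
where
\begin{gather*}
f_1=\vartheta(\LL-\gamma)\Phi,\qquad f_2=e^{\gamma(T-s)}\chi\NN,\\
f_3=-\nu e^{\gamma(T-s)}\big(\mathop{\rm div}(z\nabla\chi)+\nabla\chi\cdot\nabla z\big).
\end{gather*}

{\it Step 3} (contradiction). By \eqref{Phi}, $[f_1]\le CT^{-3/2}$. For $r=\alpha$ and $r=p$, H\"older's inequality and \eqref{GN} give
$$
\int_0^T\!\!\int_{O_1}|w|^r|Z||\phi|\le|w|^r_{L^{2+r}}|Z|_{L^{2+r}}|\phi|_{L^{2+r}}\le C\delta^r\|Z\|_\HH\|\phi\|_\HH ,
$$
and the same holds for $\tilde w$. As $\delta^r\le T^{-2}$, \eqref{N} implies $[f_2]\le CT^{-2}\|Z\|_\HH$. Next we use \eqref{chi}, the identity $\chi\nabla z=\nabla(\chi z)-z\nabla\chi$ and the bound $\|z\|_{\HH([0,T],O_1)}\le2\delta$ to get
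$$
[f_3]\le CT^{-2}\|Z\|_\HH+Ce^{\gamma T-T^2}.
$$
Since $\|Z\|_\HH\le\|W\|_\HH+CT^{1/2}$, Lemma~\ref{L:lin}(ii) yields
$$
\|W\|_\HH\le CT^{-1}\|W\|_\HH+CT^{-1/2}+CTe^{\gamma T-T^2}.
$$
If $C_1$ is large, then $\|W\|_\HH\le\frac12$ and $2\delta<\frac12$. But then
$$
2\delta\ge\|\chi z(T)\|=\|\Phi+W(T)\|\ge\tfrac12 ,
$$
which is impossible.
\end{proof}

\subsection{Lower bound for the dissipation}

We now show that a solution can leave a neighbourhood of $v=1$ only by dissipating some energy.

\begin{lemma}\label{L:dis}
There is $K\ge2$ with the following property. Let $\sigma=1$, let \eqref{T} hold, and set $\theta=T^{-K}$. If
$$
R'\le\theta,\qquad\e'\le\theta,\qquad\|v(0)-1\|_{L^2(O_3)}\le\theta ,
$$
then
$$
\E\int_0^T\!\!\int_{O_3}|\nabla v|^2\,dy\,ds\ge\theta^2/4 .
$$
\end{lemma}

\begin{proof}
In this proof the exponents hidden in $\prec$ do not depend on $K$. Let $\Omega_0$ be the event $\{\int_0^T\!\int_{O_3}|\nabla v|^2<\theta^2\}$. It suffices to show that $\pP\Omega_0\le\frac34$. Let $\tau$ be the first $s\le T$ for which $\int_0^s\!\int_{O_3}|\nabla v|^2=\theta^2$, and let $\tau=T$ if there is none. For $j=1,2$ take a function $0\le\psi_j\le1$, equal to one in $O_j$ and to zero outside $O_{j+1}$, with $|\nabla\psi_j|\le1$.
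\smallskip

{\it Step 1} (martingale terms). Let $I=\E\sup_{s\le\tau}\|\psi_2v(s)\|^2$; this is finite by Proposition~\ref{P:wp}. From \eqref{locv} with $\psi=\psi_2^2$ and \eqref{mart} we get
$$
I\le C|O_3|+C\theta\big(T|O_3|\,I\big)^{1/2}+2\theta TI .
$$
As $2\theta T\le\frac12$, it follows that $I\prec1$. Consider the martingales
$$
\MM_1(s)=\int_0^s\lag\psi_1v,d\xi\rag,\qquad\MM_2(s)=\int\psi_1(y)\xi(s,y)\,dy .
$$
By \eqref{mart}, $\E\sup_{s\le\tau}|\MM_j|\prec\theta$. So, by the Chebyshev inequality, there is an event $\Omega_1$ with $\pP\Omega_1\ge\frac{11}{12}$ on which
$$
\sup_{s\le\tau}\|\psi_2v\|\prec1,\qquad\sup_{s\le\tau}\big(|\MM_1|+|\MM_2|\big)\prec\theta .
$$
Below we work on $\Omega_0\cap\Omega_1$. There $\tau=T$ and $\|v\|_{\HH([0,T],O_2)}\prec1$.
\smallskip

{\it Step 2} (the modulus). Relation \eqref{locv} with $\psi=\psi_1$ gives
\begin{equation}\label{mass}
\sup_{s\le T}\Big|\int\psi_1(|v|^2-1)\Big|\prec\theta .
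\end{equation}
Let $c(s)=\int\psi_1v\big/\!\int\psi_1$ and $v'=v-c$. Then $|c|\prec1$. By the Poincar\'e inequality and \eqref{GN}, in the cylinder $[0,T]\times O_2$ we have
$$
|v'|_{L^1}+|v'|_{L^2}\prec\theta,\qquad|v'|_{L^{p+2}}\prec1 .
$$
Hence, by H\"older's inequality,
$$
\iint|v'|^{p+1}\le\Big(\iint|v'|\Big)^{\frac1{p+1}}\Big(\iint|v'|^{p+2}\Big)^{\frac p{p+1}}\prec\theta^{\frac1{p+1}} .
$$
Since $\int\psi_1|v|^2=|c|^2\int\psi_1+\int\psi_1|v'|^2$, estimate \eqref{mass} implies that
$\int_0^T\big||c|^2-1\big|\,ds\prec\theta$. Finally,
$$
|F(v)|\le C(1+|c|^{p+1})\big(\big||c|^2-1\big|+|v'|\big)+C|v'|^{p+1}.
$$
Therefore $|F(v)|_{L^1([0,T]\times O_2)}\prec\theta^{1/(p+1)}$.
\smallskip

{\it Step 3} (the phase). Integrating \eqref{v} against $\psi_1$ and using the last estimate, we find that
$$
\sup_{s\le T}\Big|\int\psi_1(v-1)\Big|\prec\theta^{\frac1{p+1}} .
$$
Since $|v-1|^2=(|v|^2-1)-2\Re(v-1)$, this relation, \eqref{mass} and the definition of $\Omega_0$ give
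$$
\|v-1\|^2_{\HH([0,T],O_1)}\prec\theta^{\frac1{p+1}}=T^{-\frac K{p+1}} .
$$
We fix $K$ so large that this implies $\|v-1\|_{\HH([0,T],O_1)}\le\delta$. Then $\pP(\Omega_0\cap\Omega_1)\le\frac23$ by Lemma~\ref{L:esc}, and $\pP\Omega_0\le\frac23+\frac1{12}=\frac34$.
\end{proof}

\section{Energy bounds and stationary solutions}\label{S:4}

\subsection{Coercivity}

For $\la\ge1$ we denote
$$
T_\la=C_1\ln\frac{10\la}{\e},\qquad
\pi_\la(t)=L^{-n}\int_{\T_L}\pP\big\{2\la<|u(t,x)|\le4\la\big\}\,dx .
$$

\begin{proposition}\label{P:coer}
There is $K_1\ge1$ such that if $\la\ge1$,
\begin{equation}\label{adm}
\la^p\ge(1+R)T_\la^{K_1}\qquad\text{and}\qquad h\ge T_\la\la^{-p},
\end{equation}
then for any solution and any $t_0\ge0$
\begin{equation}\label{coer}
\int_{t_0}^{t_0+h}\pi_\la(t)\,dt\le T_\la^{K_1}\la^{-p-2}\int_{t_0}^{t_0+2h}D(t)\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $T=T_\la$, $\theta=T^{-K}$ and $r=3T^4\la^{-p/2}$. If $K_1$ is large, then \eqref{adm} implies that
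\begin{equation}\label{small}
2r<1,\qquad R\la^{-p}\le\theta,\qquad B^{1/2}\la^{-p/2}\le\theta .
\end{equation}
The exponents hidden in $\prec$ below do not depend on $K_1$. Let $U_x\subset\T_L$ be the ball of radius $r$ centred at $x$, and let $m=m(t,x)$ be the mean value of $u(t)$ in $U_x$. The event $\{2\la<|u(t,x)|\le4\la\}$ is covered by the three events
\begin{align*}
\Gamma_1&=\{|u(t,x)-m|>\la\},\\
\Gamma_2&=\Big\{\int_{U_x}|u(t,x')-m|^2dx'>\theta^2\la^2(5\la)^{-np/2}\Big\},\\
\Gamma_3&=\{\la<|m|\le5\la\}\setminus\Gamma_2 .
\end{align*}
Denote by $P_j(t)$ the average of $\pP\Gamma_j$ over $x\in\T_L$. Note that $r^2\prec\la^{-p}$ and $|U_x|\la^{np/2}\prec1$. We use the bound $\|u(t)-m(t,\cdot)\|\le r\|\nabla u(t)\|$ for $\Gamma_1$ and the Poincar\'e inequality in $U_x$ for $\Gamma_2$. With the Chebyshev inequality they give
\begin{equation}\label{P12}
P_1(t)+P_2(t)\prec\la^{-p-2}D(t).
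\end{equation}

The event $\Gamma_3$ and the number $m$ are determined by $u(t)$. On $\Gamma_3$ we regard $u(t)$ as a new initial condition and make the rescaling \eqref{resc} with this $m$, with $x_0=x$ and $\sigma=1$. Then $\la<A\le5\la$ and $3T^4\ell\le r$. By \eqref{small} and the definition of $\Gamma_2$, all assumptions of Lemma~\ref{L:dis} hold. Since $|\nabla_yv|^2dy\,ds=A^{-2}\ell^{-n}|\nabla_xu|^2dx\,dt$, that lemma and the Markov property imply that
$$
\frac{\theta^2}4\,\pP\Gamma_3\le\la^{-2}(5\la)^{np/2}\ \E\int_t^{t+T\la^{-p}}\!\!\int_{U_x}|\nabla u|^2 .
$$
Averaging in $x$, we get
\begin{equation}\label{P3}
P_3(t)\prec\la^{-2}\int_t^{t+T\la^{-p}}D(t')\,dt' .
\end{equation}
Now integrate \eqref{P12} and \eqref{P3} over $t\in[t_0,t_0+h]$. In \eqref{P3}, Fubini's theorem produces the factor $T\la^{-p}$ and an integral of $D$ over a part of $[t_0,t_0+2h]$. This proves \eqref{coer} if $K_1$ is large enough.
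\end{proof}

Suppose that $\la^p\ge T_\la^{K'}$ for some $K'\ge1$. Then $p\ln\la\ge K'$, so for any $K''\le K'$ the function $\la'\mapsto T_{\la'}^{K''}\la'^{-p}$ decreases on $[\la,\infty)$. In particular, conditions \eqref{adm} remain true when $\la$ is increased.

\subsection{Proof of Theorem A}

{\it Step 1.} Let $\la$ and $h$ satisfy \eqref{adm}. We have
$$
M(t)\le4\la^2+16\sum_{j\ge0}(2^j\la)^2\,\pi_{2^j\la}(t),\qquad T_{2^j\la}\le(1+j)T_\la .
$$
Applying \eqref{coer} to each term, we obtain
$$
\int_{t_0}^{t_0+h}M\le4\la^2h+h_\la\int_{t_0}^{t_0+2h}D,\qquad h_\la:=C_2T_\la^{K_1}\la^{-p},
$$
with some $C_2\ge1$. We may take $h=h_\la$, and then
\begin{equation}\label{MD}
\frac1h\int_{t_0}^{t_0+h}M\le4\la^2+\int_{t_0}^{t_0+2h}D .
\end{equation}

{\it Step 2.} Fix $t>0$ and assume that $\la\ge1$ satisfies
\begin{equation}\label{adm2}
\la^p\ge R_t\,T_\la^{K_2},
\end{equation}
where $K_2>K_1$. This condition also remains true when $\la$ is increased. It implies that $R_th_\la\le C_22^{K_1-K_2}$. So for large $K_2$ the number $h=h_\la$ satisfies $e^{4Rh}\le\frac43$ and $4Bh\le1$. On the segment $[t_0,t_0+2h]$ consider the function
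$$
Y(t')=e^{-2R(t'-t_0)}M(t')-2B(t'-t_0).
$$
Then $Y\le M$, and $\dot Y\le-D$ by \eqref{bal}. Thus $Y$ does not increase, and \eqref{MD} gives
$$
Y(t_0+2h)\le4\la^2+M(t_0)-Y(t_0+2h).
$$
It follows that $M(t_0+2h)\le\frac23M(t_0)+4\la^2$. Also, $M\le\frac43(M(t_0)+1)$ on the whole segment. Therefore
\begin{equation}\label{step}
M(t_0)\le48\la^2\quad\Longrightarrow\quad
M(t_0+2h_\la)\le36\la^2,\quad\sup_{[t_0,t_0+2h_\la]}M\le66\la^2 .
\end{equation}

{\it Step 3.} Let $\la_j=(4/3)^{j/2}\la$, so that $36\la_j^2=48\la_{j-1}^2$. Choose $J$ such that $M(0)\le48\la_J^2$, and apply \eqref{step} successively with $\la_J,\dots,\la_1$. We find a time
$$
t_1\le2\sum_{j\ge1}h_{\la_j}\le Ch_\la
$$
at which $M(t_1)\le48\la^2$. The constant $C$ depends neither on $J$ nor on $K_2$, so $t_1\le1/R_t\le t$ if $K_2$ is large. From the time $t_1$ on we iterate \eqref{step} with the same $\la$, and get $M(t)\le66\la^2$.

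It remains to choose $\la$. Let $\Lambda_t=\ln(10R_t/\e)\ge2$ and $\la^p=R_t\Lambda_t^{\kappa_1}$. Then $T_\la\le C(1+\kappa_1)\Lambda_t$, so \eqref{adm2} holds if $\kappa_1$ is a large enough constant. This proves \eqref{A}.\qed

\subsection{Proof of Theorem B}\label{S:B}

{\it Step 1} (existence and the upper bound). Take $u_0=0$. By Theorem~A and \eqref{bal}, the function $M$ and the time averages of $D$ over $[0,t]$, $t\ge1$, are bounded. So the time averages of the laws of $u$ are tight in $L^2(\T_L)$. Since the process is Feller, their limit points are stationary measures. These measures are translation-invariant, as the law of $\zeta$ is.

Now take any stationary measure. Integrating \eqref{A} with $t=1$ against it, we see that $M$ is bounded uniformly in $L$, and for $R\ge1$ we get the upper bound in \eqref{B}. Integrating \eqref{bal} and \eqref{coer} in the same way, we find that
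\begin{equation}\label{stat}
D=RM+\e^2B_L,\qquad\pi_\la\le2T_\la^{K_1}\la^{-p-2}D\quad\text{for }\la\ge\la(R,\e).
\end{equation}

{\it Step 2} (the lower bound). Let $u$ be a stationary solution and $R\ge1$. Use the rescaling \eqref{resc} with $\sigma=0$ and $m=R^{1/p}$, and take $T=C_1\ln(2m/\e)\le C\Lambda$. Then $R'=1$, and \eqref{T} holds if $L\ge\Lambda^\kappa$ with a large $\kappa$. By Lemma~\ref{L:esc},
$$
\E\|v\|^2_{\HH([0,T],O_1)}\ge\delta^2/3 .
$$
On the other hand, apply \eqref{locv} with $\psi=\psi_1^2$, where $\psi_1$ is as in the proof of Lemma~\ref{L:dis}. Estimating the term with $\nabla\psi$ by Young's inequality and the martingale by \eqref{mart}, we get
$$
\E\|v\|^2_{\HH([0,T],O_1)}\prec\E\int_{O_2}|v(0)|^2+\E\int_0^T\!\!\int_{O_2}|v|^2+\e'^2 .
$$
We average both inequalities over $x_0\in\T_L$ and use that $\e'^2\le B\e/R=10Be^{-\Lambda}$. The result is
$$
\Lambda^{-C}\le R^{-2/p}M+10Be^{-\Lambda}.
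$$
For large $\Lambda$ this gives the lower bound in \eqref{B}.
\smallskip

{\it Step 3} (the whole space). In $\R^n$ the process $\zeta$ is the centred Gaussian field with $\E\,\zeta(t,x)\zeta(t',x')=0$ and
\begin{equation}\label{cov}
\E\,\zeta(t,x)\overline{\zeta(t',x')}=\frac{2\min\{t,t'\}}{(2\pi)^n}\int_{\R^n}b(k)^2e^{ik\cdot(x-x')}dk .
\end{equation}
A \emph{weak solution} is a pair $(u,\zeta)$ on some probability space with three properties: $\zeta$ has this law; for each $t$ its increments after time $t$ are independent of $(u,\zeta)|_{[0,t]}$; and a.s.\ $u\in L^{p+1}_{loc}$ satisfies \eqref{1} in the sense of distributions.

Fix $R$ and $\e$. Let $u^L$ be a stationary homogeneous solution on $\T_L$ from Step~1 and let $\zeta^L$ be its noise. We regard both as periodic fields on $\R^n$. By \eqref{stat}, the quantities $\E|\nabla u^L|^2$ and $\E|u^L|^q$, $q<p+2$, are bounded uniformly in $L$. Hence for any ball $U$, any $t_1>0$ and some $r>1$, the drifts
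$$
\nu\Delta u^L+Ru^L+i|u^L|^pu^L
$$
are bounded in $L^r(\Omega\times[0,t_1],H^{-n-2}(U))$. By Kolmogorov's criterion, the $\zeta^L$ are bounded in probability in $C^{1/4}([0,t_1],L^2(U))$. So for some $\varrho>0$ the $u^L$ are bounded in probability in
$$
L^2([0,t_1],H^1(U))\cap C^{\varrho}([0,t_1],H^{-n-2}(U)).
$$
By the compact embeddings in \cite{Sim87}, the laws of $(u^L,\zeta^L)$ are tight in
$$
\Big(L^2_{loc}(\R_+\times\R^n)\cap C(\R_+,H^{-n-3}_{loc})\Big)\times C(\R_+,H^{-n-3}_{loc}).
$$
By the Prokhorov and Skorokhod theorems, we may assume that these pairs converge a.s.\ to a pair $(u,\zeta)$ along a sequence $L\to\infty$.

The moment bounds show that $u^L\to u$ in $L^q(\Omega\times[0,t_1]\times U)$ for every $q<p+2$. With $q=p+1$ we can pass to the limit in the equation, and with $q=2$ in \eqref{B}. The covariances of $\zeta^L$ are Riemann sums for \eqref{cov}, so $\zeta$ has the required law. Independence of the increments from the past, stationarity and homogeneity are preserved under convergence in law. The moments of $u$ and $\nabla u$ are finite by lower semicontinuity.\qed

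\section{Dirichlet conditions and remaining questions}\label{S:5}

1) {\it Proof of Theorem C.} Proposition~\ref{P:wp} and its proof remain valid for the Dirichlet problem with $\e=0$ and any real $a$. In particular, $\|u(t')\|\le e^{R(t'-t)}\|u(t)\|$ for $t'\ge t$. So it suffices to find $A_0$ such that
$$
\|u(0)\|\ge A_0\quad\Longrightarrow\quad\|u(1)\|\le\tfrac12\|u(0)\| .
$$
Suppose that there is no such $A_0$. Then there are solutions $u_j$ with $A_j=\|u_j(0)\|\to\infty$ and $\|u_j(1)\|>A_j/2$. Let $v_j=u_j/A_j$, extended by zero outside $\OO$.
\smallskip

{\it Step 1.} The $v_j$ are bounded in $\HH([0,1],\R^n)$, hence in $L^{p+2}$, and $\|v_j(t)\|\ge e^{-R}/2$ for $0\le t\le1$. The functions $|v_j|^2$ are bounded in $L^2([0,1],W^{1,1}(\OO))$. By \eqref{loc}, their time derivatives are bounded in $L^1([0,1],H^{-n-2}(\OO))$. By the Aubin--Lions--Simon lemma \cite{Sim87}, they form a precompact set in $L^1([0,1]\times\OO)$. So along a subsequence $|v_j|\to r$ in $L^2$ and almost everywhere. The limit belongs to $L^2([0,1],H^1(\R^n))$, vanishes outside $\OO$, and is not identically zero.
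\smallskip

{\it Step 2.} Write
$$
V_j(t,x,x')=v_j(t,x)\overline{v_j(t,x')}=|v_j(t,x)|\,|v_j(t,x')|\,\Theta_j,\qquad|\Theta_j|\le1 .
$$
We may assume that $\Theta_j\to\Theta$ weakly-$*$ in $L^\infty$. In $(0,1)\times\OO\times\OO$ we have
$$
\dot V_j=(\nu\Delta_x+\bar\nu\Delta_{x'}+2R)V_j+iA_j^p\big(|v_j(t,x)|^p-|v_j(t,x')|^p\big)V_j .
$$
The functions $(|v_j(t,x)|^p-|v_j(t,x')|^p)|V_j|$ converge almost everywhere and are bounded in $L^{(p+2)/(p+1)}$, so they converge in $L^1$. Dividing the equation by $A_j^p$ and passing to the limit in distributions, we see that
$$
r(t,x)\,r(t,x')\,\Theta=0\quad\text{a.e.\ on }\ S=\{(t,x,x'):r(t,x)\ne r(t,x')\}.
$$
This is trivially true also when $x$ or $x'$ lies outside $\OO$.
\smallskip

{\it Step 3.} For $d>0$ let $S_d=S\cap\{|x-x'|<d\}$. By Step 2 and the bound on $\nabla v_j$,
$$
\int_{S_d}\big(r(t,x)^2+r(t,x')^2\big)=\lim_{j\to\infty}\int_{S_d}|v_j(t,x)-v_j(t,x')|^2\le C'd^{\,n+2},
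$$
where $C'$ does not depend on $d$. Substituting $x'=x+d\,y$ with $|y|<1$, we conclude that the quotients
$$
d^{-1}\big(r(t,x+d\,y)-r(t,x)\big)
$$
tend to zero in measure on the set $\{(t,x,y):r(t,x)>0\}$ as $d\to0$. They also converge in $L^2$ to $y\cdot\nabla r$. Hence $\nabla r=0$ a.e.\ on $\{r>0\}$, and therefore a.e.\ in $[0,1]\times\R^n$. Since $r$ vanishes outside $\OO$, we get $r\equiv0$, contrary to Step~1.\qed
\medskip

\noindent
2) The proof of Theorem~A needs $a>0$, since for $a\le0$ the operator $\LL_1$ has no exponentially growing modes. It needs $p\le4/n$ for \eqref{GN}, and it needs the lower bound in \eqref{b} to excite waves with $|k|$ of order $A^{p/2}$ for all large $A$. We do not know whether the energy stays bounded in the periodic problem when $a\le0$, or when the force has bounded spectrum. We also leave open whether the logarithms in \eqref{B} can be removed, and whether the stationary solution in $\R^n$ is unique in law.

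\begin{thebibliography}{BBCL24}

\bibitem[AK02]{AK02}
I.~S. Aranson and L.~Kramer, \emph{The world of the complex Ginzburg--Landau equation}, Rev. Mod. Phys. \textbf{74} (2002), 99--143.

\bibitem[BBCL24]{BBCL24}
J.~Bedrossian, A.~Blumenthal, K.~Callis and K.~Liss, \emph{Existence of stationary measures for partially damped SDEs with generic, Euler-type nonlinearities}, arXiv:2407.16592.

\bibitem[BL22]{BL22}
J.~Bedrossian and K.~Liss, \emph{Stationary measures for stochastic differential equations with degenerate damping}, arXiv:2206.02240.

\bibitem[BS83]{BS83}
C.~S. Bretherton and E.~A. Spiegel, \emph{Intermittency through modulational instability}, Phys. Lett. A \textbf{96} (1983), 152--156.

\bibitem[DZ92]{DZ92}
G.~Da Prato and J.~Zabczyk, \emph{Stochastic Equations in Infinite Dimensions}, Cambridge University Press, 1992.

\bibitem[EH01]{EH01}
J.-P. Eckmann and M.~Hairer, \emph{Invariant measures for stochastic partial differential equations in unbounded domains}, Nonlinearity \textbf{14} (2001), 133--151.

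\bibitem[GKW91]{GKW91}
J.~A. Glazier, P.~Kolodner and H.~Williams, \emph{Dispersive chaos}, J. Stat. Phys. \textbf{64} (1991), 945--960.

\bibitem[HM15]{HM15}
D.~P. Herzog and J.~C. Mattingly, \emph{Noise-induced stabilization of planar flows I}, Electron. J. Probab. \textbf{20} (2015), no.~111.

\bibitem[KN13]{KN13}
S.~Kuksin and V.~Nersesyan, \emph{Stochastic CGL equations without linear dispersion in any space dimension}, Stoch. PDE: Anal. Comp. \textbf{1} (2013), 389--423.

\bibitem[KS04]{KS04}
S.~Kuksin and A.~Shirikyan, \emph{Randomly forced CGL equation: stationary measures and the inviscid limit}, J. Phys. A \textbf{37} (2004), 3805--3822.

\bibitem[KS12]{KS12}
S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem[Kuk99]{K99}
S.~Kuksin, \emph{A stochastic nonlinear Schr\"odinger equation I: a priori estimates}, Proc. Steklov Inst. Math. \textbf{225} (1999), 219--242.

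\bibitem[NZ23]{NZ23}
V.~Nersesyan and M.~Zhao, \emph{Exponential mixing for the white-forced complex Ginzburg--Landau equation in the whole space}, arXiv:2308.04918.

\bibitem[PSKK98]{PSKK98}
S.~Popp, O.~Stiller, E.~Kuznetsov and L.~Kramer, \emph{The cubic complex Ginzburg--Landau equation for a backward bifurcation}, Physica D \textbf{114} (1998), 81--107.

\bibitem[Rou02]{Rou02}
J.~Rougemont, \emph{Space-time invariant measures, entropy, and dimension for stochastic Ginzburg--Landau equations}, Comm. Math. Phys. \textbf{225} (2002), 423--448.

\bibitem[Sim87]{Sim87}
J.~Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. \textbf{146} (1987), 65--96.

\bibitem[SK91]{SK91}
W.~Sch\"opf and L.~Kramer, \emph{Small-amplitude periodic and chaotic solutions of the complex Ginzburg--Landau equation for a subcritical bifurcation}, Phys. Rev. Lett. \textbf{66} (1991), 2316--2319.

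\end{thebibliography}
\end{document}
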